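\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Entropy bounds for zero divisors]{Entropy bounds for zero divisors of non-commutative polynomials in discrete random matrices}
\author{Claude}
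\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-zero non-commutative polynomial in independent discrete $N\times N$ Wigner matrices, or in matrices with independent entries, has a kernel of dimension at least $k$ with probability at most $e^{-ckN}$, for all $1\leq k\leq N$. The order of the exponent is optimal. The only correction is a bounded parity term, which can occur for symmetric or skew-symmetric matrices of odd size.

It follows that, for arbitrarily dependent random matrices over a finite alphabet, the expected dimension of the kernel is controlled by the entropy deficit divided by $N$. This is a sharp finite-dimensional counterpart of the theorem that full free entropy dimension excludes zero divisors.
\end{abstract}

\maketitle

\section{Introduction}

A guiding principle of Voiculescu's theory of free entropy is that a tuple of operators with much entropy cannot be algebraically degenerate. Mai, Speicher and Weber \cite{MSW} and Shlyakhtenko \cite{Shl} turned this into a theorem: if $X=(X_1,\dots,X_n)$ has full non-microstates free entropy dimension, then $P(X)$ has trivial kernel for every non-zero non-commutative polynomial $P$. For free variables without atoms this is due to Shlyakhtenko and Skoufranis \cite{SS}. Mai, Speicher and Yin \cite{MSY} went on to matrices of polynomials, where the rank of $P(X)$ turns out to be the inner rank of $P$.

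One of the motivations for these results came from polynomials in $N\times N$ random matrices. There, however, they only describe the limit, and so they cannot distinguish an invertible matrix from one with a kernel of dimension $N/\log N$. If the entries have a joint density, invertibility for finite $N$ is an algebraic matter; see \cite{CMMPY}. If the entries are discrete, kernels do occur, and one has to ask how much entropy they cost. Counting equations accounts for a cost of order $k^2$ for a kernel of dimension $k$. One expects much more, namely that
\begin{itemize}
\item the cost is of order $kN$, as for making $k$ rows degenerate;
\item and that this holds for every polynomial and on every scale, from a single zero divisor ($k=1$) up to an atom of the eigenvalue distribution ($k$ proportional to $N$).
\end{itemize}

We prove both statements. For instance, for $P\neq0$ and independent discrete complex Wigner matrices $X_1,\dots,X_n$ of large size, Theorem \ref{main} gives
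\begin{equation}\label{intro1}
\PP\big(\dim\ker P(X)\geq k\big)\leq e^{-ckN}\qquad\text{for all $k\geq1$}.
\end{equation}
It also covers real symmetric matrices, matrices without symmetry, and matrices of polynomials. As a consequence, independence can be replaced by entropy. If $\tilde X$ is \emph{any} random tuple, with relative entropy $h$ with respect to $X$, then
\begin{equation}\label{intro2}
\E\dim\ker P(\tilde X)\leq C\,\frac{h+e^{-cN}}{N}.
\end{equation}
The condition $h=o(N^2)$ plays the role of full entropy dimension and excludes macroscopic kernels. The condition $h=o(N)$ gives invertibility with probability tending to one.

Already for $P(X)=X_1$ the bound \eqref{intro1} has a long history. For $k=1$ it is the theorem of Kahn, Koml\'os and Szemer\'edi \cite{KKS} for independent signs, and that of Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} for symmetric sign matrices; the sharp rates are in \cite{Tik} and \cite{OAI}. For independent entries, Rudelson \cite{Rud} reached $k\leq c\sqrt N$, and Hunter, Kwan, Sauermann and Sawhney \cite{HKSS} reached all $k$. Symmetric matrices were treated for all $k$ by Liang, Yu and Yu \cite{LYY}. For polynomials, the closest results known to us are the least singular value estimates in \cite{CGH} and \cite{Han}, which serve to prove convergence to the Brown measure. We know of no published bound like \eqref{intro1} for general polynomials.

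Our proof uses none of these theorems. We linearize $P$, embed the coefficients into the $q$-adic integers for one fixed prime $q$, and build kernel vectors one digit at a time, up to an exponentially large modulus. A kernel of dimension $k$ offers $q^k$ choices for each digit. Either most choices keep the vector free of arithmetic structure, and then there are far more such vectors than expected. Or we meet a single vector with exponentially many (in $k$) structured multiples, and such vectors are very rare.

Several ingredients have their origin elsewhere. Counting kernel vectors modulo a fixed integer, with a coding condition on the vectors, is Wood's moment method \cite{Wood}. Comparison with lazy variables is used as in \cite{KKS}, and stopping at the first structured scale is modelled on \cite{RV}. Proposition \ref{moments} adapts the idea of \cite{CJMS} to keep only a thin off-diagonal block and to take moments over a random vector; modulo prime powers, their conditioned Littlewood--Offord theorem can be replaced by a short Fourier computation. The induction in Proposition \ref{macro}, which plays the kernel against the cokernel, follows the reduction arguments of \cite{MSW,MSY}.

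The result has limits. The constant $c$ depends on $P$, so that it controls the multiplicity of any prescribed eigenvalue, but not of all eigenvalues at once. The matrices are not normalized. Their entries must lie in a finitely generated ring, which includes all finitely supported and all integer-valued distributions; no moments are needed.

\section{Flat matrices and counting modulo prime powers}\label{sec:count}

We fix $\epsilon=(\epsilon_1,\dots,\epsilon_n)\in\{1,-1,0\}^n$ and put $\epsilon_0=1$. A tuple $X=(X_1,\dots,X_n)$ of $N\times N$ matrices is \emph{of type $\epsilon$} if $X_j^T=\epsilon_jX_j$ whenever $\epsilon_j\neq0$. The \emph{free entries} of $X_j$ are those in positions $i\leq l$ if $\epsilon_j=1$, those in positions $i<l$ if $\epsilon_j=-1$, and all entries if $\epsilon_j=0$. A random tuple of type $\epsilon$ is \emph{$\beta$-balanced} if its free entries are independent and each off-diagonal one takes two values $a$ and $a+1$ with probability at least $\beta$ each. Here $a$ may depend on the entry. With $X$, also $X^T=(X_1^T,\dots,X_n^T)$ is $\beta$-balanced.

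A \emph{pencil} is a tuple $L=(A_0,\dots,A_n)$ of $s\times s'$ matrices. We let $L(X)$ act on $N\times s$ matrices $V$ by
$$L(X)V:=VA_0+\sum_{j=1}^nX_jVA_j,$$
and we write $V_i$ for the $i$-th row of $V$. A \emph{skew-symmetrizer} of a square pencil is an $s\times s$ matrix $\Gamma$ with
\begin{equation}\label{skew}
\Gamma A_j^T+\epsilon_jA_j\Gamma^T=0\qquad\text{for $j=0,\dots,n$}.
\end{equation}

Throughout, $q$ is an odd prime, $\Z_q$ is the ring of $q$-adic integers, and $Q$ is a power of $q$. We put $e(x)=e^{2\pi ix}$. For a vector $x$ over $\Z/Q$, let $\|x\|_Q$ be the Euclidean distance from $x/Q$ to the integer lattice. It satisfies the triangle inequality. For an $N\times N$ matrix $M$ over $\Z/Q$ we put $\En(M):=\sum_{i\neq l}\|M_{il}\|_Q^2$.

All statements concern sufficiently large $N$, and constants never depend on $N$, $Q$ or $k$. We call $Q$ \emph{moderate} if $q\leq Q\leq e^{c_0N}$. The constant $c_0>0$ is chosen last, sufficiently small in terms of all the other constants.

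We will use Odlyzko's observation: if a random vector over $\F_q$ has independent coordinates with atoms at most $1-\beta$, then a linear map of rank $r$ sends it to a given point with probability at most $(1-\beta)^r$. To see this, condition on all but $r$ suitable coordinates. A \emph{$\mu$-lazy} variable, for $\mu\leq\frac14$, takes each of the values $\pm1$ with probability $\mu/2$ and is $0$ otherwise. Its characteristic function $\psi(x)=1-2\mu\sin^2(\pi x/Q)$ on $\Z/Q$ satisfies
\begin{equation}\label{lazy}
e^{-4\pi^2\mu\|x\|_Q^2}\leq\psi(x)\leq e^{-8\mu\|x\|_Q^2}.
\end{equation}
Lazy vectors and matrices have independent lazy entries.

\begin{definition}
Let $0<\delta<\frac14$. A matrix $V\in(\Z/Q)^{N\times s}$ is \emph{$\delta$-flat} if $\|V\lambda\|_Q^2\geq\delta N$ for every non-zero column $\lambda\in(\Z/Q)^s$.
\end{definition}

For $Q\geq q$, a flat matrix has rank $s$ modulo $q$. The aim of this section is to count flat solutions of $L(X)V=0$. Fourier inversion will lead us to the sums
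$$S_\sigma(V):=\sum_{Y,Z\in(\Z/Q)^{N\times s}}\exp\big(-\sigma\,\En(YV^T+VZ^T)\big),\qquad\sigma>0.$$
The next two propositions show that they are small on average, and that their non-trivial terms are uniformly small. We write $\E_V$ for the uniform average over $(\Z/Q)^{N\times s}$.

\begin{proposition}\label{moments}
Given $q,s,\delta,\sigma$ and an integer $t\geq1$, there is $C$ such that, for moderate $Q$,
$$\E_V\big[\one_{\{V\text{ is $\delta$-flat}\}}\,S_\sigma(V)^t\big]\leq Q^C.$$
\end{proposition}

\begin{proof}
We put
$$\mu=\min\Big\{\frac14,\frac{\sigma}{4\pi^2}\Big\},\quad p=2t,\quad b=\frac{2\mu\delta}{pq^2},\quad d=\Big\lfloor\frac{bN}{16p\log q}\Big\rfloor.$$

(i) Let $I\subset\{1,\dots,N\}$ have $d$ elements, let $J$ be its complement, and let $V_I,V_J$ consist of the corresponding rows of $V$. Keeping only the terms of $\En$ in $I\times J$ and $J\times I$, we obtain from \eqref{lazy} that $S_\sigma(V)\leq S_I(V)^2$, where
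\begin{align*}
S_I(V)&:=\sum_{Y_I,Z_J}\ \prod_{i\in I,\,l\in J}\psi(Y_iV_l^T+Z_lV_i^T)\\
&\phantom{:}=Q^{sN}\,\PP(HV_I=0,\ H^TV_J=0)
\end{align*}
and $H$ is a $\mu$-lazy $J\times I$ matrix.

Let $V$ be $\delta$-flat and let $I$ be uniformly random. By Hoeffding's inequality for sampling without replacement, $V_I$ is $\frac\delta2$-flat with probability at least $1-Q^se^{-8\delta^2d}\geq\frac12$. It therefore suffices to fix $I$ and a $\frac\delta2$-flat $V_I$, and to bound $\E_{V_J}S_I(V)^p$ by a power of $Q$.

(ii) Let $\mathbf H$ be a $\mu$-lazy $J\times pd$ matrix, and let $\mathbf V$ be the block diagonal matrix with $p$ blocks $V_I$. Then
$$S_I(V)^p=Q^{psN}\,\PP(\mathbf H\mathbf V=0,\ \mathbf H^TV_J=0).$$
Denote by $\nu(\mathbf H)$ the dimension of the kernel of $\mathbf H$ in $\F_q^{pd}$. As $\mathbf H$ has an invertible minor of order $pd-\nu(\mathbf H)$, a uniform $V_J$ satisfies $\mathbf H^TV_J=0$ with probability at most $Q^{-s(pd-\nu(\mathbf H))}$. Hence
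\begin{equation}\label{tall}
\E_{V_J}S_I(V)^p\leq Q^{ps|J|}\,\E\big[\one_{\{\mathbf H\mathbf V=0\}}\,Q^{s\nu(\mathbf H)}\big].
\end{equation}

(iii) Let $h$ be one row of $\mathbf H$ and let $W\subset\F_q^{pd}$ be a subspace of dimension $\nu$. Put
\begin{align*}
\pi(W)&:=Q^{ps}\,\PP(h\mathbf V=0,\ h\perp W)\\
&\phantom{:}=\sum_{\lambda\in(\Z/Q)^{ps}}\frac1{|W|}\sum_{w\in W}\E\,e\Big(\frac{h(\mathbf V\lambda+(Q/q)w)}{Q}\Big).
\end{align*}
If $q\lambda\neq0$, then
$$\|\mathbf V\lambda+(Q/q)w\|_Q^2\geq q^{-2}\|\mathbf V(q\lambda)\|_Q^2\geq\frac{\delta d}{2q^2}.$$
By \eqref{lazy}, these $\lambda$ contribute at most $Q^{ps}e^{-2bpd}\leq e^{-bpd}$ in total. The same estimate applies to all $\lambda\neq0$ if $W=0$, so that $\pi(0)\leq1+e^{-bpd}$. In general there remain $q^{ps}$ values of $\lambda$ with $q\lambda=0$. Each of them contributes
$$\E\big[e(h\mathbf V\lambda/Q)\one_{\{h\perp W\}}\big]\leq\PP(h\perp W)\leq(1-\mu)^\nu.$$
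Since $b\leq\mu$ and $\nu\leq pd$, there is a constant $\nu_0\geq1$ with
$$\pi(W)\leq(q^{ps}+1)e^{-b\nu}\leq e^{-b\nu/2}\qquad\text{for $\nu\geq\nu_0$}.$$

(iv) There are at most $q^{pd\nu}\leq e^{b\nu N/16}$ subspaces of dimension $\nu$. Moreover, $|J|\geq N/2$ and $Q^s\leq e^{bN/16}$. As the rows of $\mathbf H$ are independent, the right-hand side of \eqref{tall} is at most
$$Q^{s\nu_0}\pi(0)^{|J|}+\sum_{\nu\geq\nu_0}Q^{s\nu}e^{b\nu N/16}e^{-b\nu N/4}\leq2Q^{s\nu_0}+1.$$
Thus we may take $C=s\nu_0+2$.
\end{proof}

\begin{proposition}\label{gap}
Let $Q$ be moderate, let $V$ be $\delta$-flat, and let $M=YV^T+VZ^T$. If $\En(M)\leq\delta N/100$, then $M=0$.
\end{proposition}

\begin{proof}
Call $x\in\Z^N$ \emph{short} if $\|Mx\|_Q^2\leq\delta N/49$. The standard basis vectors $e_l$ are short, since a diagonal entry contributes at most $\frac14$. We have $Mx=Y(V^Tx)+V(Z^Tx)$. So flatness shows that, for every signed sum $x$ of at most six short vectors,
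\begin{equation}\label{six}
V^Tx=0\quad\Longrightarrow\quad Z^Tx=0.
\end{equation}

Let now $x$ be $\mu$-lazy with $\mu=\delta/100$. Representing $M/Q$ by a real matrix with entries in $[-\frac12,\frac12]$, we see that $\E\|Mx\|_Q^2\leq\mu(\En(M)+N/4)\leq\delta N/200$. Thus $x$ is short with probability at least $\frac34$. On the other hand, Fourier inversion, flatness and \eqref{lazy} give
$$\PP(V^Tx=u)\leq Q^{-s}\big(1+Q^se^{-8\mu\delta N}\big)\leq\tfrac54Q^{-s}\qquad\text{for all $u\in(\Z/Q)^s$}.$$
So the vectors $V^Tx$ with $x$ short fill more than half of $(\Z/Q)^s$. Consequently, every $u$ can be written as $V^T(x+x')$ with short $x,x'$.

Put $\varphi(u):=Z^T(x+x')$. By \eqref{six}, the map $\varphi$ is well defined and additive, and $\varphi(V^Te_l)=Z^Te_l$ for all $l$. Regarding $\varphi$ as a matrix, we get $Z^T=\varphi V^T$ and hence $M=(Y+V\varphi)V^T$. Every row of $M$ is therefore of the form $(V\lambda)^T$. Its squared norm is less than $\delta N$, so it vanishes by flatness.
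\end{proof}

Together, these propositions give the counting theorem.

\begin{theorem}\label{count}
Let $X$ be $\beta$-balanced over $\Z_q$. Let $L$ be an $s\times s$ pencil over $\Z_q$ such that $(A_1^T,\dots,A_n^T)$ has rank $s$ modulo $q$. Given $\delta$, there is $C$ such that the following holds for moderate $Q$.
\begin{itemize}
\item[(a)] If $\mathcal A\subset(\Z/Q)^{N\times s}$ has density $\alpha$, then the expected number of $\delta$-flat $V\in\mathcal A$ with $L(X)V=0$ is at most $Q^C\sqrt\alpha$.
\item[(b)] The expected number of all $\delta$-flat $V$ with $L(X)V=0$ is at most $g_Q+1$, where $g_Q$ is the number of skew-symmetrizers of $L$ over $\Z/Q$.
\end{itemize}
\end{theorem}

\begin{proof}
We have
\begin{equation}\label{fourier}
\PP(L(X)V=0)=Q^{-sN}\sum_{\Theta\in(\Z/Q)^{N\times s}}\E\,e\big(\Tr(\Theta^TL(X)V)/Q\big).
\end{equation}
With $M_j:=\Theta A_j^TV^T+\epsilon_jVA_j\Theta^T$ and $X_0:=1$, one checks that
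\begin{equation}\label{pairing}
\Tr(\Theta^TX_jVA_j)=\frac1{1+|\epsilon_j|}\sum_{i,l}(X_j)_{il}(M_j)_{il}.
\end{equation}
In particular, a free off-diagonal entry $\xi=(X_j)_{il}$ has the coefficient $(M_j)_{il}$. Since
$$|\E\,e(x\xi/Q)|\leq1-2\beta+2\beta|\cos(\pi x/Q)|\leq e^{-8\beta\|x\|_Q^2},$$
the summand in \eqref{fourier} has modulus at most $\exp(-4\beta\sum_{j\geq1}\En(M_j))$. The map $\Theta\mapsto(\Theta A_j^T)_{j\geq1}$ is injective, so
\begin{equation}\label{product}
\sum_\Theta\exp\Big(-\sigma\sum_{j\geq1}\En(M_j)\Big)\leq S_\sigma(V)^n\qquad\text{for all $\sigma>0$}.
\end{equation}
Part (a) now follows from the Cauchy--Schwarz inequality and Proposition \ref{moments} with $t=2n$.

For (b), consider first those $\Theta$ for which $M_j\neq0$ for some $j\geq1$. By Proposition \ref{gap}, \eqref{product} and Proposition \ref{moments}, their total contribution is at most
$$e^{-\beta\delta N/50}\,\E_V\big[\one_{\{V\text{ is $\delta$-flat}\}}S_{2\beta}(V)^n\big]\leq\tfrac12.$$
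Suppose next that $V$ is flat and $M_1=\dots=M_n=0$. Both $V^T$ and $(A_1^T,\dots,A_n^T)$ have right inverses. Hence $\Theta=V\Gamma$ for a unique $\Gamma$, and $\Gamma$ ranges over the group $\mathcal G$ of solutions of \eqref{skew} for $j\geq1$. By \eqref{pairing}, these $\Theta$ contribute
$$\sum_{\Gamma\in\mathcal G}e\Big(\sum_iV_iA_0\Gamma^TV_i^T/Q\Big)$$
to the sum in \eqref{fourier}. This is the sum of a character of $\mathcal G$ and thus non-negative for every $V$. We may therefore drop the flatness condition, and obtain the upper bound
$$\sum_{\Gamma\in\mathcal G}\big(\E_v\,e(vA_0\Gamma^Tv^T/Q)\big)^N,$$
where $v$ is a uniform row. The squared modulus of the inner average is at most $\PP_v\big(v(A_0\Gamma^T+\Gamma A_0^T)=0\big)$. This is at most $1/q$ unless $\Gamma$ is a skew-symmetrizer. So the sum is at most $g_Q+Q^{s^2}q^{-N/2}\leq g_Q+\frac12$.
\end{proof}

\section{Entropy and zero divisors}

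We now come to the main result. By an \emph{ensemble} of type $\epsilon$ we mean a random tuple $X$ of type $\epsilon$ for every size $N$, with independent free entries, for which there are a finitely generated subring $R\subset\C$, non-zero $d_1,\dots,d_n\in R$ and $\beta>0$ such that:
\begin{itemize}
\item all entries lie in $R$;
\item every free off-diagonal entry of $X_j$ takes two values $a$ and $a+d_j$ with probability at least $\beta$ each.
\end{itemize}
Polynomials in complex Wigner matrices, with independent real and imaginary parts, correspond to
\begin{equation}\label{herm}
\epsilon=(1,-1,\dots,1,-1),\qquad P=P'(z_1+iz_2,\dots,z_{n-1}+iz_n).
\end{equation}

The \emph{inner rank} of a matrix $P$ over $\C\langle z_1,\dots,z_n\rangle$ is the least $\rho$ such that $P$ is the product of a matrix with $\rho$ columns and a matrix with $\rho$ rows. Clearly $\rk P(X)\leq\rho N$. A square matrix is \emph{full} if its inner rank equals its size. Every non-zero polynomial is a full $1\times1$ matrix.

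\begin{theorem}\label{main}
Let $X$ be an ensemble of type $\epsilon$, and let $P$ be a matrix over $\C\langle z_1,\dots,z_n\rangle$ of inner rank $\rho$. Then there are $c>0$ and an integer $\kappa\geq0$ such that, for all large $N$,
$$\PP\big(\rk P(X)\leq\rho N-\kappa_N-k\big)\leq e^{-ckN}\qquad\text{for all $k\geq1$},$$
where $\kappa_N=0$ for even $N$ and $\kappa_N=\kappa$ for odd $N$. One can take $\kappa=0$ in each of the following cases:
\begin{itemize}
\item[(a)] $\epsilon=(0,\dots,0)$;
\item[(b)] $\epsilon$ and $P$ are as in \eqref{herm};
\item[(c)] $P$ is square, and invertible at some tuple of type $\epsilon$ of odd size.
\end{itemize}
\end{theorem}

The entropy inequality follows at once.

\begin{corollary}\label{entropy}
In the situation of Theorem \ref{main}, let $\tilde X$ be any random tuple of large size $N$, and let $h$ be the relative entropy of its law with respect to that of $X$. Then
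$$\E\big(\rho N-\kappa_N-\rk P(\tilde X)\big)_+\leq\frac{2h+4e^{-cN/2}}{cN}.$$
\end{corollary}

Indeed, put $D(X)=(\rho N-\kappa_N-\rk P(X))_+$. Theorem \ref{main} gives $\E e^{cND(X)/2}\leq1+2e^{-cN/2}$, and the Gibbs variational inequality states that $\frac{cN}2\E D(\tilde X)\leq h+\log\E e^{cND(X)/2}$. Note that if $X$ is uniform on the set $\Omega$ of all tuples with free entries in a fixed finite alphabet, and $\tilde X$ takes values in $\Omega$, then $h$ is the deficit $\log|\Omega|-H(\tilde X)$ of the Shannon entropy.

Subsection \ref{sub:pencils} introduces the pencils to which the problem will be reduced. In Subsection \ref{sub:field} we show that few of their kernel vectors modulo $q$ are degenerate. In Subsection \ref{sub:lift} we lift this to high powers of $q$, and Subsection \ref{sub:proof} completes the proof.

\subsection{Irreducible pencils}\label{sub:pencils}

Let $L$ be an $s\times s'$ pencil over a field $F$. For a space $U\subset F^s$ of rows we put $UL:=\sum_{j=0}^nUA_j$. We call $L$ \emph{non-shrinking} if $\dim UL\geq\dim U$ for all $U$, and we call $U$ \emph{tight} if equality holds. We call $L$ \emph{irreducible} if it is square and non-shrinking, if $0$ and $F^s$ are its only tight subspaces, and if $A_j\neq0$ for some $j\geq1$.

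Let $L^T:=(A_0^T,\dots,A_n^T)$. Then $L^T(X^T)$ is the adjoint of $L(X)$ for the pairing $\Tr(\Theta^TV)$. If $L$ is square, both properties pass from $L$ to $L^T$, because $U=(WL^T)^\perp$ satisfies $UL\subset W^\perp$. For a row $u$ we put
$$W_u:=\{\theta\in F^{s'}\mid\theta(uA_j)^T=0\text{ for all $j\geq1$}\}.$$
If $L$ is irreducible, then no $u\neq0$ is annihilated by all of $A_1,\dots,A_n$. For $s=1$ this holds by definition, and for $s\geq2$ such a $u$ would span a tight subspace. Thus $W_u\neq F^s$ for $u\neq0$. The same argument for $L^T$ shows that $(A_1^T,\dots,A_n^T)$ has rank $s$.

\begin{lemma}\label{schur}
Let $L$ be irreducible over $\C$. The space of its skew-symmetrizers has dimension $a(L)\in\{0,1\}$. If $a(L)=1$, then $\dim\ker L(X)\equiv sN\pmod 2$ for every tuple $X$ of type $\epsilon$ and size $N$.
\end{lemma}

\begin{proof}
Let $\Gamma\neq0$ satisfy \eqref{skew} and put $U=\{u\mid u\Gamma=0\}$. If $\epsilon_j\neq0$, then $UA_j\Gamma^T=0$ by \eqref{skew}. If $\epsilon_j=0$, then even $A_j\Gamma^T=0$. So $UL$ lies in $\{w\mid w\Gamma^T=0\}$, which has the same dimension as $U$. Irreducibility gives $U=0$. Thus all non-zero skew-symmetrizers are invertible, which over $\C$ forces $a(L)\leq1$. By \eqref{pairing}, the bilinear form $(V',V)\mapsto\Tr((V'\Gamma)^TL(X)V)$ is alternating. Hence $L(X)$ has even rank.
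\end{proof}

\subsection{Kernels over the residue field}\label{sub:field}

In this subsection $X$ is $\beta$-balanced over $\F_q$, and all pencils are over $\F_q$. The constants will depend on $X$ only through $\beta$.

\begin{lemma}\label{exposure}
Let $L$ be an $s\times s$ pencil. Let $\mathcal V$ be the space of all $V\in\F_q^{N\times s}$ with $V_i\in U_i$ for all $i$, where $U_1,\dots,U_N\subset\F_q^s$ are given subspaces. Put $\K=\mathcal V\cap\ker L(X)$ and $\K^\ast=(L(X)\mathcal V)^\perp$. Let $r$ be the minimum, over $u\neq0$, of the codimension in $\K^\ast$ of
$$\K^\ast_u:=\{\Theta\in\K^\ast\mid\text{all rows of $\Theta$ lie in $W_u$}\}.$$
Then, for all integers $\ell\geq1$ and all $r_0$,
$$\PP\big(\dim\K>s(\ell-1),\ r\geq r_0\big)\leq\big(Nq^s(1-\beta)^{r_0-s\ell}\big)^\ell.$$
\end{lemma}

\begin{proof}
If $\dim\K>s(\ell-1)$, we can successively choose $V^1,\dots,V^\ell\in\K$ and indices $i_1,\dots,i_\ell$ such that $u_a:=V^a_{i_a}\neq0$ and $V^a_{i_b}=0$ for $b<a$. We fix the data $(i_a,u_a)_a$, for which there are at most $(Nq^s)^\ell$ choices, and put $D=\{i_1,\dots,i_\ell\}$.

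Let $x_{a,j}$ be the column $i_a$ of $X_j$ with the rows in $D$ deleted. All entries of all the $x_{a,j}$ are independent, and they are independent of the entries of $X$ having both indices outside $D$. We expose the latter first, and then $x_\ell,\dots,x_1$, where $x_a=(x_{a,j})_j$.

Let $\Xi_a$ be the space of the matrices $L(X)V$ with the rows in $D$ deleted, where $V\in\mathcal V$ vanishes in the rows $i_1,\dots,i_a$. It is known before $x_a$ is exposed. The equation $L(X)V^a=0$ says that $x_a$ lies in the kernel of the linear map
$$x\mapsto\sum_{j\geq1}x_j\,u_aA_j\mod\Xi_a.$$
Let $r_a$ be the rank of this map. Every $\Theta\in\K^\ast$ vanishing in the rows $D$ annihilates $\Xi_a$, and its pairing with the displayed sum is $\sum_jx_j^T\Theta(u_aA_j)^T$. This functional of $x$ is zero only if $\Theta\in\K^\ast_{u_a}$. These $\Theta$ form a subspace of codimension at most $s\ell$ in $\K^\ast$, so $r_a\geq r-s\ell$.

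Given the past, the event that $r_a\geq r_0-s\ell$ and that $x_a$ lies in the kernel has probability at most $(1-\beta)^{r_0-s\ell}$. Multiplying these $\ell$ bounds proves the lemma.
\end{proof}

We first exclude macroscopic kernels.

\begin{proposition}\label{macro}
Let $L$ be a non-shrinking $s\times s'$ pencil and $\eta>0$. There is $c>0$ such that $\PP(\dim\ker L(X)\geq\eta N)\leq e^{-cN^2}$.
\end{proposition}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial.

We may assume that $s'=s$. Indeed, sums of tight subspaces are tight, since
$$\dim(U+U')L\leq\dim UL+\dim U'L-\dim(U\cap U')L.$$
Let $U_0$ be the largest tight subspace. If $s'>s$, there is $w\notin U_0L$. Composing $L$ with the quotient map by $w$ keeps it non-shrinking and can only enlarge the kernel.

Suppose that some $u\neq0$ satisfies $uA_j=0$ for all $j\geq1$. Then $uA_0\neq0$, and $L$ induces a non-shrinking pencil $L'$ from $\F_q^s/\F_qu$ to $\F_q^s/\F_quA_0$. Since $L(X)$ is injective on matrices whose rows are multiples of $u$, its kernel embeds into that of $L'(X)$. The induction hypothesis applies.

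Otherwise every $W_u$ with $u\neq0$ is a proper subspace. We use Lemma \ref{exposure} with $\mathcal V=\F_q^{N\times s}$, so that $\K^\ast=\ker L^T(X^T)$ and $\dim\K^\ast=\dim\K$. The restriction of $L^T$ to $W_u$ is non-shrinking. By induction, we have $\dim\K_u^\ast<\eta N/2$ for all $u\neq0$, outside an event of probability $e^{-c'N^2}$. Then $\dim\K\geq\eta N$ implies $r\geq\eta N/2$, and the lemma with $\ell=\lceil\eta N/(8s)\rceil$ gives the claim.
\end{proof}

For a set $S$ of indices and a non-zero column $\lambda\in\F_q^s$ we put
$$\K_{S,\lambda}:=\{V\in\ker L(X)\mid V_i\lambda=0\text{ for all $i\notin S$}\}.$$

\begin{proposition}\label{base}
Let $L$ be irreducible. There are $\gamma\in(0,\frac14]$ and $c>0$ such that, for all $k\geq1$,
$$\PP\big(\dim\K_{S,\lambda}\geq k\text{ for some $\lambda\neq0$ and some $|S|\leq\gamma N$}\big)\leq e^{-ckN}.$$
\end{proposition}

\begin{proof}
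We may assume $k\leq sN$. For $u,\lambda\neq0$, let $L_{u,\lambda}$ be the pencil from $W_u$ to $\F_q^s/\F_q\lambda^T$ induced by $L^T$. It is non-shrinking, because $W_u$ is proper and $L^T$ increases the dimension of every proper non-zero subspace. By Proposition \ref{macro}, there is an event $\mathcal B$ of probability at most $e^{-c'N^2}$ outside which all $L_{u,\lambda}(X^T)$ have kernels of dimension less than $N/4$.

Fix $\lambda$ and $S$ with $|S|\leq N/4$, and use Lemma \ref{exposure} with
$$\mathcal V=\{V\mid V_i\lambda=0\text{ for all $i\notin S$}\}.$$
Then $\K=\K_{S,\lambda}$ and $\dim\K^\ast\geq3N/4$. For $\Theta\in\K^\ast$, all rows of $L^T(X^T)\Theta$ are multiples of $\lambda^T$. Hence $\K_u^\ast\subset\ker L_{u,\lambda}(X^T)$, and $r\geq N/2$ outside $\mathcal B$. The number $\ell=\lceil k/(8s^2)\rceil$ satisfies $s(\ell-1)<k$ and $s\ell\leq N/4$. So
$$\PP\big(\{\dim\K_{S,\lambda}\geq k\}\setminus\mathcal B\big)\leq\big(Nq^se^{-\beta N/4}\big)^\ell\leq e^{-\beta N\ell/8}.$$
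Choose $\gamma$ so small that there are at most $e^{\beta N/16}$ pairs $(S,\lambda)$ with $|S|\leq\gamma N$. The probability in question is then at most $e^{-\beta N\ell/16}+e^{-c'N^2}$, which is at most $e^{-ckN}$ for a suitable $c>0$.
\end{proof}

The following deterministic lemma converts this into a statement about a random kernel vector.

\begin{lemma}\label{spread}
Let $K\subset\F_q^{N\times s}$ be a subspace of dimension $k$ and let $\lambda\neq0$. Suppose that, for every $S$ with $|S|\leq\gamma N$, the space $\{U\in K\mid U_i\lambda=0\text{ for all $i\notin S$}\}$ has dimension at most $k/2$. Then, for every $y\in\F_q^N$, the proportion of $U\in K$ for which $U\lambda$ differs from $y$ in at most $\gamma N/4$ coordinates is at most $e^{-\gamma k/8}$.
\end{lemma}

\begin{proof}
Let $t=\lceil k/2\rceil$. Choose $U\in K$ and indices $i_1,\dots,i_t$ uniformly and independently. For $a<t$, the space $K_a=\{U'\in K\mid U'_{i_b}\lambda=0\text{ for $b\leq a$}\}$ has dimension greater than $k/2$. So the functional $U'\mapsto U'_i\lambda$ is non-zero on $K_a$ for more than $\gamma N$ indices $i$.

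Given $i_1,\dots,i_a$ and the event that $U\lambda$ agrees with $y$ there, $U$ is uniform on a coset of $K_a$. Hence $U\lambda$ disagrees with $y$ at $i_{a+1}$ with conditional probability at least $\gamma/2$. The probability of agreement at all $t$ indices is thus at most $(1-\gamma/2)^t\leq(1-\gamma/4)^{2t}$. It is also at least $(1-\gamma/4)^t$ times the proportion in question.
\end{proof}

\subsection{Lifting to prime powers}\label{sub:lift}

We measure the arithmetic structure of $V\in(\Z/Q)^{N\times s}$ by the size of
$$T_Q(V):=\{\lambda\in(\Z/Q)^s\mid\|V\lambda\|_Q^2\leq N/40\}.$$
The next lemma is a standard application of dissociated sets and Riesz products, as in Rudin's inequality; compare \cite[Chapter 4]{TV}.

\begin{lemma}\label{rare}
For every integer $d\geq1$, the set of all $V$ with $|T_Q(V)|>3^{d-1}$ has density at most $(Q^se^{-N/8})^d$.
\end{lemma}

\begin{proof}
A set is dissociated if it satisfies no non-trivial linear relation with coefficients in $\{0,\pm1\}$. A maximal dissociated subset of $T_Q(V)$ spans $T_Q(V)$ with such coefficients. So $T_Q(V)$ contains a dissociated set $\{\lambda_1,\dots,\lambda_d\}$, and we fix one of the at most $Q^{sd}$ possibilities.

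For a uniform row $v$, put $f(v)=\sum_a\cos(2\pi v\lambda_a/Q)$. We use the inequality $e^{x/2}\leq\cosh\frac12+x\sinh\frac12$ for $|x|\leq1$ and expand the product. By dissociation, all non-constant terms have mean zero, so that $\E e^{f(v)/2}\leq(\cosh\frac12)^d\leq e^{d/8}$. If all $\lambda_a$ lie in $T_Q(V)$, then $\sum_if(V_i)\geq dN(1-2\pi^2/40)\geq dN/2$. By Markov's inequality, this has probability at most $e^{-dN/8}$.
\end{proof}

We can now prove the main estimate for a single pencil.

\begin{proposition}\label{qadic}
Let $X$ be $\beta$-balanced over $\Z_q$, and let $L$ be an $s\times s$ pencil over $\Z_q$ which is irreducible modulo $q$. Let $a\in\{0,1\}$ be such that $g_Q\leq Q^a$ for all $Q$. Then there is $c>0$ such that, over the field of $q$-adic numbers,
$$\PP(\dim\ker L(X)\geq k)\leq e^{-ckN}\qquad\text{for all $k\geq a+1$}.$$
\end{proposition}

\begin{proof}
Take $\gamma$ from Proposition \ref{base} for the reduction of $L$, and put $\delta=\gamma/(40q^2)$. Flat will mean $\delta$-flat; modulo $Q=1$ this condition is empty. Let $Q_\ast=q^m$ be the largest moderate modulus, so that $Q_\ast\geq e^{c_0N/2}$.

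If $\dim\ker L(X)\geq k$, we choose a direct summand $\Lambda\subset\Z_q^{N\times s}$ of rank $k$ inside the kernel. Then $\Lambda/Q\Lambda$ embeds into the kernel of $L(X)$ modulo $Q$, for every $Q$.

(i) For $d\geq1$, let $\mathcal B_d$ be the event that, for some moderate $Q$, there is a flat $V$ modulo $Q$ with $L(X)V=0$ and $|T_Q(V)|>3^{d-1}$. By Theorem \ref{count}(a) and Lemma \ref{rare},
$$\PP(\mathcal B_d)\leq m\,Q_\ast^C\,(Q_\ast^se^{-N/8})^{d/2}\leq e^{-dN/20}.$$

(ii) Suppose that $V$ is flat modulo $Q$, and that $V'\equiv V\pmod Q$ is not flat modulo $qQ$. Call $\lambda\in(\Z/qQ)^s$ a \emph{witness} for $V'$ if $\lambda\neq0$ and $\|V'\lambda\|_{qQ}^2<\delta N$. A witness is not divisible by $q$, since $\|V'(q\lambda')\|_{qQ}=\|V\lambda'\|_Q$. Moreover,
$$\|V\lambda\|_Q^2=\|qV'\lambda\|_{qQ}^2\leq q^2\delta N\leq N/40.$$
So every witness reduces modulo $Q$ to an element of $T_Q(V)$, and this element is non-zero if $Q\geq q$.

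(iii) We first treat $k\geq k_0$, for a large constant $k_0\geq8$. Put $d=\lceil\gamma k/20\rceil$, so that $3^{d-1}\leq e^{\gamma k/16}$. We discard $\mathcal B_d$ and the event of Proposition \ref{base} with $\lfloor k/2\rfloor+1$ in place of $k$. Their total probability is at most $e^{-c'kN}$. Lemma \ref{spread} then applies to $K=\Lambda/q\Lambda$ and every $\lambda\neq0$.

Let $1\leq Q<Q_\ast$ and let $V\in\Lambda$ be flat modulo $Q$. Its class has the $q^k$ lifts $V+QU$ in $\Lambda/qQ\Lambda$, where $U\in K$. By (ii), at most $q^s|T_Q(V)|\leq q^se^{\gamma k/16}$ vectors $\lambda$ can be witnesses for any of them. If $V+QU$ and $V+QU'$ have a common witness $\lambda$, then
$$\|(U-U')\lambda\|_q^2=\|Q(U-U')\lambda\|_{qQ}^2<4\delta N.$$
Thus $U\lambda$ and $U'\lambda$ differ modulo $q$ in fewer than $4q^2\delta N\leq\gamma N/4$ coordinates. By Lemma \ref{spread}, the proportion of lifts which are not flat is at most
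$$q^se^{\gamma k/16}e^{-\gamma k/8}\leq\tfrac12,$$
provided that $k_0$ is large enough.

Starting from $Q=1$, we obtain at least $(q^k/2)^m\geq Q_\ast^{k/2}$ flat solutions modulo $Q_\ast$. By Theorem \ref{count}(b) and Markov's inequality, this has probability at most
$$(Q_\ast+1)Q_\ast^{-k/2}\leq Q_\ast^{-k/4}\leq e^{-c_0kN/8}.$$

(iv) For the finitely many remaining $k$ it suffices to treat $k=a+1$. We discard $\mathcal B_1$ and the event of Proposition \ref{base} for dimension $1$. Then every $V\in\Lambda\setminus q\Lambda$ is flat modulo $q$, because $V\lambda$ has more than $\gamma N$ non-zero coordinates for each non-zero $\lambda\in\F_q^s$. If $V$ is flat modulo a moderate $Q$, then $T_Q(V)=\{0\}$, and by (ii) it is flat modulo $qQ$. So there are at least $Q_\ast^{a+1}/2$ flat solutions modulo $Q_\ast$. By Theorem \ref{count}(b), this has probability at most
$$2(Q_\ast^a+1)Q_\ast^{-a-1}\leq4e^{-c_0N/2}.\qedhere$$
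\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sub:proof}

It remains to combine Proposition \ref{qadic} with two algebraic reductions, which are proved in the appendix.

\begin{proof}[Proof of Theorem \ref{main}]
A matrix of inner rank $\rho$ over the free algebra has a full $\rho\times\rho$ submatrix \cite[Theorem 5.4.9]{Cohn}. So we may assume that $P$ is full. In case (c) it is so already. Let $L_1,\dots,L_r$ be the irreducible pencils from Proposition \ref{linearize}, of sizes $s_1,\dots,s_r$. If $r=0$, there is nothing to prove.

Fix $L=L_b$. Replacing $X_j$ by $X_j/d_j$ and $A_j$ by $d_jA_j$ makes $X$ balanced and changes neither irreducibility nor $a(L)$. We enlarge $R$ by the $1/d_j$ and the coefficients of $L$, and embed it into $\Z_q$ by Proposition \ref{embed}. This preserves ranks. Hence Proposition \ref{qadic} gives
$$\PP(\dim\ker L_b(X)\geq k)\leq e^{-c'kN}\qquad\text{for $k\geq a(L_b)+1$}.$$

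Put $\pi_b=1$ if $a(L_b)=1$ and $s_bN$ is odd, and $\pi_b=0$ otherwise. If $a(L_b)=1$, then $\dim\ker L_b(X)\equiv\pi_b\pmod2$ by Lemma \ref{schur}, so a dimension greater than $\pi_b$ is at least $2$. In all cases we get
$$\PP(\dim\ker L_b(X)\geq\pi_b+k)\leq e^{-c'kN}\qquad\text{for $k\geq1$}.$$
Let $\kappa$ be the number of $b$ with $a(L_b)=1$ and $s_b$ odd. Then $\sum_b\pi_b=\kappa_N$. If $\dim\ker P(X)\geq\kappa_N+k$, then $\dim\ker L_b(X)\geq\pi_b+\lceil k/r\rceil$ for some $b$. This has probability at most $re^{-c'kN/r}$, which proves the inequality.

In case (a), equation \eqref{skew} gives $\Gamma A_j^T=0$ for all $j\geq1$. In case (b) we have $A_{2j}=iA_{2j-1}$, and the equations for $2j-1$ and $2j$ lead to the same conclusion. Since $(A_1^T,\dots,A_n^T)$ has full rank, it follows that $\Gamma=0$, and so $\kappa=0$. Finally, if $\kappa>0$, then by Lemma \ref{schur} some $L_b$, and hence $P$, is singular at every tuple of type $\epsilon$ of odd size. This settles (c).
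\end{proof}

The first two examples show that the statement is sharp. The third applies it to matrices with dependent entries.

\begin{example}
Let $P\neq0$ be a polynomial without constant term, and let the free entries be uniform in $\{0,1\}$. With probability at least $2^{-nkN}$, the first $k$ columns of all $X_j$ vanish, and then $\dim\ker P(X)\geq k$. So the order $kN$ in Theorem \ref{main} cannot be improved. Conditioning on this event shows the same for the linear dependence on $h/N$ in Corollary \ref{entropy}.
\end{example}

\begin{example}
Let all $X_j$ be symmetric. The commutator $X_1X_2-X_2X_1$ is skew-symmetric, and thus singular for odd $N$. So $\kappa$ cannot be omitted. In contrast, case (c) applies to every polynomial which does not vanish at some tuple of scalars. This includes $z_1z_2+z_2z_1$ and $z_1z_2z_3+z_3z_2z_1$, two of the test cases in \cite{MSW}.
\end{example}

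\begin{example}
Let $N$ be divisible by $4$, and let $\tilde X$ consist of the adjacency matrices of $n$ independent uniform $N/2$-regular graphs. The number of such graphs is $2^{\binom N2}N^{-O(N)}$ \cite{MW}. So $\tilde X$ has relative entropy $O(N\log N)$ with respect to $n$ independent uniform graphs, and Corollary \ref{entropy} gives $\E\dim\ker P(\tilde X)=O(\log N)$ for every polynomial $P\neq0$.
\end{example}

We close with the finite-dimensional form of the absence of atoms, which is case (b) applied to $P-\alpha$.

\begin{corollary}
Let $P$ be a non-constant self-adjoint polynomial in independent complex Wigner matrices whose real and imaginary parts form an ensemble. Let $\mu_N$ be its empirical eigenvalue distribution. For every $\alpha\in\mathbb R$ there is $c>0$ such that, for all large $N$,
$$\PP\big(\mu_N(\{\alpha\})\geq t\big)\leq e^{-ctN^2}\qquad\text{for all $t\geq1/N$}.$$
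\end{corollary}

\begin{appendix}

\section{Linearization and reduction modulo primes}

Both reductions rest on standard algebraic tools. We include the arguments in the form in which they were used.

\begin{proposition}\label{linearize}
Let $P$ be a full matrix over $\C\langle z_1,\dots,z_n\rangle$. There are irreducible pencils $L_1,\dots,L_r$ over $\C$ such that, for every tuple $X$ of matrices,
$$\dim\ker P(X)\leq\sum_{b=1}^r\dim\ker L_b(X),$$
and $P(X)$ is singular whenever some $L_b(X)$ is. If $P$ is as in \eqref{herm}, the coefficients of each $L_b$ can be chosen to satisfy $A_{2j}=iA_{2j-1}$.
\end{proposition}

\begin{proof}
By Higman's linearization \cite[Section 5.8]{Cohn}, there are invertible matrices $G,G'$ over the free algebra and an identity matrix $1$ such that
$$G(P\oplus1)G'=A_0^T+\sum_{j=1}^nA_j^Tz_j.$$
The pencil $L=(A_0,\dots,A_n)$, of size $s$ say, then satisfies $\dim\ker L(X)=\dim\ker P(X)$. In case \eqref{herm} we linearize $P'$ and substitute afterwards.

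Diagonal sums of full matrices over the free algebra are full \cite[Section 5.5]{Cohn}, so the displayed matrix is full. If $\dim UL<\dim U$ for some $U$, then in suitable bases it would have a zero block whose side lengths add up to more than $s$. Such a matrix is not full. Hence $L$ is non-shrinking.

If $U$ is a proper non-zero tight subspace, then $L$ is block triangular in suitable bases. Its diagonal blocks are the square pencils $U\to UL$ and $\C^s/U\to\C^s/UL$, and both are non-shrinking. Iterating, we arrive at diagonal blocks which are irreducible or non-zero constants of size one. We discard the constants. Linear relations among the $A_j$ pass to all blocks.
\end{proof}

We use Cassels' embedding theorem \cite{Cas}: given a finitely generated field of characteristic zero and finitely many non-zero elements in it, there are infinitely many primes $q$ for which the field embeds into the $q$-adic numbers in such a way that these elements become units of $\Z_q$.

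\begin{proposition}\label{embed}
Let $L$ be irreducible over $\C$, with coefficients in a finitely generated subring $R\subset\C$. Then there are an odd prime $q$ and an embedding $R\to\Z_q$ such that $L$ is irreducible modulo $q$ and $g_Q\leq Q^{a(L)}$ for all powers $Q$ of $q$.
\end{proposition}

\begin{proof}
For $0<d<s$, the pairs $(U,U')$ of $d$-dimensional subspaces with $UA_j\subset U'$ for all $j$ form a closed subscheme of a product of two Grassmannians over $R$. It is projective over $R$, so its image in $\operatorname{Spec}R$ is closed. It has no point over the algebraically closed field $\C\supset R$, so the image misses the generic point. Hence there is a non-zero $\Delta\in R$ such that no such pair exists, for any $0<d<s$, after applying a homomorphism from $R$ to a field which does not annihilate $\Delta$.

We multiply $\Delta$ by a non-zero entry of some $A_j$ with $j\geq1$, and by a non-zero minor of order $s^2-a(L)$ of the linear system \eqref{skew}. Then we apply Cassels' theorem to $\Delta$ and the non-zero generators of $R$. The reduction of $L$ is irreducible by the choice of $\Delta$. Since the minor is a unit, the system \eqref{skew} has at most $Q^{a(L)}$ solutions modulo $Q$.
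\end{proof}

\end{appendix}

\end{document}
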